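\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Hh}{\mathcal H^1}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}

\title[Progressive cracks in planar elasticity]
{Progressive cracks in planar elasticity are $C^1$ and never kink}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quasistatic growth of a brittle crack in planar isotropic elasticity, governed only by energy balance and by stability under small connected extensions. The cracks are arbitrary compact connected sets of finite length. We prove that, as long as its length is continuous in time, the crack grows inside the body along a locally finite family of $C^1$ curves, without kinking or branching. Griffith's criterion and the principle of local symmetry hold at every moving tip. The proof combines the monotonicity formula of Labourie, Lemenant and Nahon with a one-sided energy comparison, a transport law for the stress intensity factors, and a rigidity property of corners.
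\end{abstract}
\maketitle

\section{Introduction}

Griffith's criterion tells when a crack advances along a known path: the elastic energy released per unit length must reach the toughness. To find the path one usually adds a second law, the \emph{principle of local symmetry} \cite{gs}, which requires the tip to be in pure opening mode. Francfort and Marigo \cite{fm} proposed to obtain both the path and the motion from the energy alone. The price is that their cracks are rough sets, which have a priori no tip, no direction and no mode. We show that these notions make sense, and that both classical laws hold, whenever a connected crack grows continuously in time.

Let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain, and let $\A e=\lambda(\operatorname{tr}e)Id+2\mu e$, with $\mu>0$ and $\lambda+\mu>0$. A \emph{crack} is a compact connected set $K\subset\overline\Omega$ with $0<\Hh(K)<\infty$. Its elastic and total energies are
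\[
E(g,K):=\min_u\int_{\Omega\setminus K}\A e(u):e(u)\,dx,\qquad \E(g,K):=E(g,K)+\Hh(K),
\]
where $u\in H^1_{loc}(\Omega\setminus K;\R^2)$ has symmetric gradient $e(u)\in L^2$ and equals $g$ on $\partial\Omega\setminus K$. Given $g\in W^{1,1}(0,T;H^1(\Omega;\R^2))$, an \emph{evolution} is a nondecreasing family of cracks $K(t)$, with displacements $u(t)$, such that for some $\ell_0>0$ and all $t$,
\begin{gather}
\E(g(t),K(t))\le\E(g(t),K')\ \text{ for all cracks }K'\supset K(t),\ \Hh(K'\setminus K(t))\le\ell_0,\label{stab}\\
\E(g(t),K(t))=\E(g(0),K(0))+2\int_0^t\!\!\int_\Omega\A e(u):e(\dot g)\,dx\,d\tau.\label{bal}
\end{gather}
It is \emph{progressive} if $t\mapsto\Hh(K(t))$ is continuous. Condition \eqref{stab} is a version, uniform in time, of the metastability used in \cite{cfm1}. Evolutions exist, even with $\ell_0=\infty$, by a theorem of Chambolle \cite{c} which extends the antiplane result of Dal Maso and Toader \cite{dt}. See \cite{fl,fs} for cracks without topological constraint.

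In those works and their sequels, the classical laws are recovered by assuming that the path is regular. Griffith's criterion is derived in \cite{dt} for finitely many tips moving on smooth disjoint curves, and the energy release rate is studied in \cite{lt,all} within classes of regular curves. Chambolle, Francfort and Marigo \cite{cfm1,cfm} obtained local symmetry along smooth paths, and found that a kink along a single regular branch is incompatible with continuity in time. Their argument compares two conditions on the kinking angle, whose incompatibility is proved for small angles and rests on numerical evidence otherwise. It leaves open the possibility that a more complicated pattern allows the crack to turn.

The study of rough tips was begun by Chambolle and Lemenant \cite{cl}, as a step toward qualitative properties of the crack path. They used Bonnet's monotonicity formula \cite{b} to define the antiplane stress intensity factor of a connected crack. Blow-up limits in planar elasticity were obtained in \cite{bcl}. The missing monotonicity formula was found recently by Labourie, Lemenant and Nahon \cite{lln}, who deduced the regularity of connected minimizers of the Griffith energy. In the scalar case the Mumford--Shah conjecture is now proved \cite{de,oa}. These regularity theorems concern minimizers under a fixed load. They do not apply to \eqref{stab}, which never allows one to remove a piece of crack, and which every crack satisfies when $g=0$.

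To state our result we use the Airy function $\phi$, which vanishes with its gradient on $K$ and satisfies
\begin{equation}\label{airy}
\A e(u)=c_0^{-1/2}\cof\nabla^2\phi,\qquad c_0:=\frac{\lambda+2\mu}{4\mu(\lambda+\mu)}.
\end{equation}
The \emph{rescaling} of $(K,\phi)$ at the point $x$ and scale $r$ is $\big((K-x)/r,\,r^{-3/2}\phi(x+r\,\cdot)\big)$. Convergence of pairs means local Hausdorff convergence of the sets and strong $H^2_{loc}$ convergence of the functions. A \emph{cracktip} is a rotation of $(L,\Phi_k)$, where $L:=(-\infty,0]\times\{0\}$ and
\[
\Phi_k:=\frac2{\sqrt\pi}\,r^{3/2}\cos^2\frac\theta2\,\Big(\frac{k_1}3\cos\frac\theta2+k_2\sin\frac\theta2\Big),\qquad|\theta|\le\pi .
\]
Here $k_1$ and $k_2$ are the stress intensity factors of the opening and sliding modes, normalized so that the energy release rate of a straight extension is $G(k):=k_1^2+k_2^2$. A point $x\in\Omega$ is \emph{active} at time $t$ if $(x,t)$ has no neighborhood in which the crack is independent of time.

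\begin{theorem}\label{main}
Let $K(t)$, $0\le t\le T$, be a progressive evolution.
\begin{enumerate}
\item[(i)] Every point of $(K(T)\setminus K(0))\cap\Omega$ has a neighborhood in which $K(T)$ is a single $C^1$ arc, passing through that point or ending at it. The part of $K(T)\setminus K(0)$ lying in a compact subset of $\Omega$ is covered by finitely many simple arcs, each described monotonically by a moving tip.
\item[(ii)] If $x$ is active at time $t$, the rescalings of $(K(t),\phi(t))$ at $x$ are relatively compact as $r\to0$, and all their limits are cracktips with
\[
k_2=0\qquad\text{and}\qquad G(k)=1.
\]
If $x\notin K(0)$, the limit is unique.
\item[(iii)] If one of the arcs $\gamma$, parametrized by arclength, starts from $x\in K(0)\cap\Omega$, it does so without a kink:
\[
\sup\{|\gamma(a)+z-2x|\,:\,z\in K(0),\ |z-x|=a\}=o(a).
\]
If $K(0)$ has a tangent half-line at $x$, then $\gamma$ is $C^1$ up to $x$.
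\end{enumerate}
\end{theorem}

No regularity is required of $K(0)$. For a general evolution, the theorem applies on each time interval without jumps. In particular, if a tip with $k_2\ne0$ starts to grow at time $t_0$, then the length has a discontinuity in $[t_0,t]$ for every $t>t_0$, whatever the shape of the extension. We do not describe the jumps themselves, nor the crack on $\partial\Omega$, and connectedness is used throughout.

After some preliminaries (Section \ref{prelim}), we derive three estimates from the formula of \cite{lln} in Section \ref{mono}. The proof then has two main steps. In Section \ref{blow} we show that the monotone quantity takes its critical value at every active point. The delicate case is that of a crack leaving a tip: its blow-up is a continuous family of minimizers, which we classify. In Section \ref{reg} we deduce that the crack grows along one arc, whose excess of length is summable over dyadic scales. This still allows spirals like those in \cite{cl}. We exclude them by showing that a rotation of the crack by an angle $\vartheta$ across scales rotates $(k_1,\sqrt3k_2)$ by the angle $\sqrt3\,\vartheta/2$, whereas a moving tip has $k_2$ close to $0$ at all small scales.

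\section{Preliminaries}\label{prelim}

A crack is arcwise connected and locally connected. If $K\subset K'$ are cracks, each component of $K'\setminus K$ is relatively open, has positive length, and has a limit point in $K$. Hence removing any family of these components leaves a crack, and $d_H(K,K')\le\Hh(K'\setminus K)$.

We write $(\phi,\psi):=\int\nabla^2\phi:\nabla^2\psi$ and $\|\phi\|_O:=\|\nabla^2\phi\|_{L^2(O)}$.

\subsection{The Airy function}
We recall the dual formulation (see \cite{c,bcl}). Let $X_K$ be the closure of $C_c^\infty(\R^2\setminus K)$ in $H^2(\Omega)$. The strains of displacements vanishing on $\partial\Omega\setminus K$ are orthogonal in $L^2$ to $\cof\nabla^2X_K$. Conversely, a symmetric field orthogonal to this space, extended by zero, satisfies the compatibility condition outside $K$. The components of the complement of $K$ in the sphere are simply connected. So this field is the strain of a displacement, which we may take to be zero outside $\overline\Omega$. The two spaces are thus orthogonal complements, and \eqref{airy} holds with $\phi\in X_K$.

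The elastic energy of the stress \eqref{airy} defines a Hilbert norm $\|\phi\|_*$ on $X_{K(0)}$, equivalent to the $H^2$ norm. Its density differs from $|\nabla^2\phi|^2$ by a multiple of $\det\nabla^2\phi$. Hence $(\phi,\psi)_*=(\phi,\psi)$ when $\psi$ has compact support. Let $h$ be the Airy function of $(g,K(0))$, which depends linearly on $g$, and let $\Pi_K$ be the orthogonal projection onto $X_K$. For $K(0)\subset K\subset K'$ we have $\phi=\Pi_Kh$, $E(g,K)=\|\phi\|_*^2$, and
\begin{equation}\label{proj}
E(g,K)-E(g,K')=\|\phi-\Pi_{K'}h\|_*^2=\min\{\|\zeta\|_*^2:\ \phi+\zeta\in X_{K'}\}.
\end{equation}

\subsection{Local solutions}
Let $B$ be a disc or the plane. A relatively closed set $K\subset B$ is \emph{admissible} if none of its components is compact. A function $\psi\in H^2_{loc}(B)$ \emph{vanishes on} $K$ if $\psi=0$ on $K$ and $\nabla\psi=0$ quasi-everywhere on $K$. Equivalently, it is locally a limit of smooth functions which are zero near $K$ \cite[Theorem 9.1.3]{ah}. We call $(K,\phi)$ a \emph{solution} if $K$ is admissible and $\phi$ is $H^2$ on bounded subsets of $B$, vanishes on $K$, and is biharmonic outside $K$.

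If $K$ meets $\overline B(x,r)$ and $B(x,2r)\subset B$, then $K$ meets every circle of the annulus $A=B(x,2r)\setminus\overline B(x,r)$. For $\psi$ vanishing on $K\cap A$, integration along the circles gives
\begin{equation}\label{poinc}
\int_A r^{-4}\psi^2+r^{-2}|\nabla\psi|^2\le C\|\psi\|_A^2 .
\end{equation}
Let $(K,\phi)$ be a solution, and let $K'$ be admissible and equal to $K$ outside such a disc $\overline B(x,r)$. The \emph{local energy release} is
\[
\RR(\phi,K'):=\inf_\zeta\int_B|\nabla^2(\phi+\zeta)|^2-|\nabla^2\phi|^2=\inf_\zeta\big(\|\zeta\|_B^2+2(\phi,\chi\zeta)\big).
\]
Here $\zeta$ has compact support, $\phi+\zeta$ vanishes on $K'$, and $\chi$ is a radial cutoff supported in $B(x,2r)$ and equal to $1$ near $\overline B(x,r)$. The two expressions agree because $(1-\chi)\zeta$ vanishes on $K$.

By \eqref{poinc} the second functional is coercive. It has a unique minimizer $\zeta$ in the closure of the competitors for $\|\cdot\|_B$. When $B=\R^2$, cutting off with \eqref{poinc} shows that this amounts to replacing compact support by $\nabla^2\zeta\in L^2$. The function $\phi':=\phi+\zeta$ is a solution for $K'$, which we call the \emph{transfer} of $\phi$ to $K'$. Comparison with $\zeta=-\chi\phi$ gives
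\begin{equation}\label{crude}
\|\phi'-\phi\|_B\le C\|\phi\|_{B(x,2r)}.
\end{equation}
In a disc, $\phi'$ is simply the solution with the same boundary data as $\phi$, so that
\begin{equation}\label{add}
\RR(\phi,K'')=\RR(\phi,K')+\RR(\phi',K'').
\end{equation}
This identity extends to the plane by the next lemma. If $K\subset K'$, then $\RR(\phi,K')=\|\phi'-\phi\|_B^2$ is a nonnegative quadratic form in $\phi$.

\begin{lemma}[Compactness]\label{comp}
Let $(K_n,\phi_n)$ be solutions in $B$, or in discs exhausting $B=\R^2$, with $\phi_n$ locally bounded in $H^2$. Then a subsequence converges to a solution $(K,\phi)$. If moreover $K_n'\to K'$, and $K_n'$ differs from $K_n$ only in a fixed disc as above, then $\RR(\phi_n,K_n')\to\RR(\phi,K')$ and the transfers converge.
\end{lemma}

\begin{proof}
Limits of admissible sets are admissible. By \v Sver\'ak's theorem \cite{sv}, applied to the functions and to their gradients, a weak limit of functions vanishing on $K_n$ vanishes on $K$. Thus a weak limit $\phi$ of $\phi_n$ is a solution. For any cutoff $\chi$, the identities $(\phi_n,\chi\phi_n)=0=(\phi,\chi\phi)$ give $\int\chi|\nabla^2\phi_n|^2\to\int\chi|\nabla^2\phi|^2$, so the convergence is strong.

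By \eqref{crude} and weak lower semicontinuity, $\liminf\RR(\phi_n,K_n')\ge\RR(\phi,K')$. Conversely, let $\zeta$ be a competitor for the limit, and let $\chi=1$ near its support and near the fixed disc. Approximate $\chi(\phi+\zeta)$ by $\psi\in C_c^\infty(B\setminus K')$. For large $n$, the function $\psi+(1-\chi)\phi_n$ vanishes on $K_n'$, which gives the opposite inequality. The transfers converge by uniqueness of the minimizer.
\end{proof}

We will use the following \emph{polygonal approximation}. Let $K\subset K'$ be admissible, of locally finite length, with $K'\setminus K$ in a closed disc $B'\subset B$. Then $K'$ is a limit of sets obtained by adding to $K$ finitely many segments in $B'$, of total length at most $\Hh(K'\setminus K)$. Each segment starts on the set already constructed, and its interior avoids that set. To see this, join finitely many points of $K'$ to $K$ by nonoverlapping arcs and inscribe polygons in them. Of each side, keep finitely many of the pieces lying outside the preceding set, including the one that contains its endpoint, if there is one.

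\begin{lemma}[Local and global release]\label{locglob}
Let $K\subset K'$ be cracks, $\phi$ the Airy function of $(g,K)$, and $B\subset\Omega$ a disc not containing $K$. Assume that $x\in K$, $K'\setminus K\subset\overline B(x,r)$, and $B(x,\rho)\subset B$ with $\rho\ge4r$. Then, with $C,\beta>0$ depending only on $\A$,
\[
E(g,K)-E(g,K')\le\RR(\phi,K')\le\big(1+C(r/\rho)^\beta\big)\big(E(g,K)-E(g,K')\big).
\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{proj}. Let $\zeta$ be the minimizer in \eqref{proj}. For $r<\rho'\le\rho/2$, cutting $\zeta$ off between the radii $\rho'$ and $2\rho'$ gives a competitor. By \eqref{poinc}, the energy of $\zeta$ outside $B(x,2\rho')$ is therefore at most $C$ times its energy in that annulus. Filling the hole and iterating, we get $\|\zeta\|^2_{\Omega\setminus B(x,\rho/2)}\le C(r/\rho)^\beta\|\zeta\|_*^2$. The cutoff with $\rho'=\rho/2$ then gives the second inequality.
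\end{proof}

\section{The monotonicity formula and its consequences}\label{mono}

\subsection{The formula}
Let $(K,\phi)$ be a solution and $x\in K$. The \emph{profile} $w$ of $\phi$ is defined by $\phi(x+e^{\xi+i\theta})=e^{3\xi/2}w(\xi,\theta)$. For functions on the circle put
\[
q(f):=\int\big(f''^2-\tfrac52f'^2+\tfrac9{16}f^2\big)d\theta,\qquad
\langle f,g\rangle:=3\int\big(f'g'+\tfrac34fg\big)d\theta,
\]
and $|f|_\circ^2:=\langle f,f\rangle$. If $f=f'=0$ at $\theta=\pm\pi$, we can expand $f$ in frequencies $n\in\frac12+\mathbb Z$, on which $q$ has the symbol $(n^2-\frac14)(n^2-\frac94)\ge0$. Hence, for such $f$,
\begin{equation}\label{gap}
q(f)\ge c\,\dist_{H^2}(f,N)^2,
\end{equation}
where the kernel $N$ has the orthonormal basis
\[
n_1:=\tfrac2{3\sqrt\pi}\cos^3\tfrac\theta2,\qquad n_2:=\tfrac2{\sqrt{3\pi}}\cos^2\tfrac\theta2\sin\tfrac\theta2=-\tfrac2{\sqrt3}\,n_1' .
\]
The profile of $\Phi_k$ is $k_1n_1+\sqrt3k_2n_2$. Define functions of $\xi$ by
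\[
D(w):=q(w)+\int\big(w_{\xi\xi}^2+2w_{\xi\theta}^2+\tfrac12w_\xi^2\big)d\theta,\qquad
\tilde D(w):=D(w)+\int w_\xi^2\,d\theta .
\]
For a.e.\ $\xi$ these forms are nonnegative on functions vanishing on an admissible set through $x$, and then $D\le\tilde D\le3D$. We use the same letters for the associated bilinear forms. Finally, at $\xi=\log r$, put
\[
Q(x,r):=|w|_\circ^2+3\int\big(w_\xi^2-ww_\xi-ww_{\xi\xi}\big)d\theta+\frac3r\int_{-\infty}^{\log r}e^{\xi}\tilde D(w)\,d\xi .
\]
This is three times the quantity $\mathbf M$ of \cite{lln}.

\begin{theorem}[{\cite[Section 3]{lln}}]\label{LLN}
The function $Q(x,\cdot)$ has a locally absolutely continuous representative, and
\[
r\,\partial_rQ=3D(w)\ge0,\qquad0\le Q(x,r)\le Cr^{-1}\|\phi\|^2_{B(x,r)}.
\]
The last term in $Q$ differs from $3r^{-1}\|\phi\|^2_{B(x,r)}$ by the integral on the circle of a quadratic expression in $w,w_\xi$. If $\zeta$ has compact support and profile $z$, and vanishes on an admissible set through $x$, then
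\begin{equation}\label{ident}
(\phi,\zeta)=\int e^\xi\tilde D(w,z)\,d\xi .
\end{equation}
\end{theorem}

Identity \eqref{ident} is an integration by parts. It does not use the equation for $\phi$, and it extends by linearity to sums of functions vanishing on different admissible sets through $x$.

We write $Q(x):=Q(x,0^+)$, and $Q(\phi;x,r)$ when the function must be specified. At the tip of $(L,\Phi_k)$,
\begin{equation}\label{QG}
Q=k_1^2+3k_2^2\ \ge\ G(k).
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $r^{-1}\|\phi\|^2_{B(x,r)}+|w(\log r)|_\circ^2\le CQ(x,r)$.
\item[(b)] If $(K_n,\phi_n)\to(K,\phi)$ and $K_n\ni x_n\to x$, then $Q(\phi_n;x_n,r)\to Q(x,r)$ and $\limsup Q(\phi_n;x_n)\le Q(x)$.
\item[(c)] A solution in $\R^2$ for which $Q(0,\cdot)$ is a positive constant is a cracktip. If $Q(x)>0$, every blow-up sequence at $x$ has a subsequence converging to a cracktip with $k_1^2+3k_2^2=Q(x)$.
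\item[(d)] The set $\{x\in K:Q(x)\ge1\}$ is locally finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The definition of $Q$ gives $|w|_\circ^2\le2Q+CD(w)$ a.e. Moreover $|w_\xi|_\circ^2\le CD(w)$, and the integral of $|\nabla^2\phi|^2$ on the circle is at most $C(D(w)+|w|_\circ^2)$. Integration gives (a). In (b), the functions $Q(\phi_n;x_n,\cdot)$ converge in $L^1_{loc}$, hence pointwise by monotonicity.

In (c) we have $D(w)=0$, so $\phi=\Phi_k$ after a rotation, by \eqref{gap}. Since $\Phi_k$ and $\nabla\Phi_k$ vanish together only on $L$, we get $K=L$. The second assertion follows from (a), (b) and Lemma \ref{comp}. Finally, suppose that points $x_n\ne x$ with $Q\ge1$ tend to $x$. Then $Q(x)\ge1$, and a blow-up at scale $|x_n-x|$ gives a cracktip with $Q\ge1$ at a point other than its tip. This contradicts (c).
\end{proof}

\subsection{Bounds for the energy release}
We use two classical facts. The first is Irwin's formula (see \cite{gr}): when a straight tip with factors $k$ is prolonged, energy is released at the rate $G(k)$. In particular
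\begin{equation}\label{irwin}
\RR(\Phi_k,L+ae_1)=G(k)\,a\qquad(a\in\R),
\end{equation}
the transfer being a translate of $\Phi_k$.

The second is the expansion of Amestoy and Leblond \cite{al}, used in this way in \cite{cfm,lln}. A unit segment added at the tip of $(L,\Phi_k)$ with a small angle $\vartheta$ releases $G(k)\pm2k_1k_2\vartheta+O(\vartheta^2)$, the sign depending on the orientation. When $k_1=0$ it releases $k_2^2\big(1+(\frac32-\frac8{\pi^2})\vartheta^2+o(\vartheta^2)\big)$. So if $k_2\ne0$, some kink releases more than $G(k)$. This gives the following.

\begin{lemma}\label{kink}
If $G(k)\ge1$ and $\RR(\Phi_k,L\cup S)\le\Hh(S)$ for every segment $S$ starting at $0$, then $k=(\pm1,0)$.
\end{lemma}

\begin{lemma}[Upper bound]\label{upper}
Let $(K,\phi)$ be a solution in $B$. All sets below are admissible and of locally finite length.
\begin{enumerate}
\item[(a)] If $B$ has radius $R$ and $K\subset K'\subset K\cup\frac14B$, then
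$\RR(\phi,K')\le CR^{-1}\|\phi\|_B^2\,\Hh(K'\setminus K)$.
\item[(b)] Let $x\in K$ with $Q(x)<1$, and fix a disc $B_0\subset B$ centered at $x$. There are $\kappa<1$ and $r>0$ such that $\RR(\psi,H')\le\kappa\Hh(H'\setminus H)$ for every solution $(H,\psi)$ with $\|\psi-\phi\|_{H^2(B_0)}\le r$ and every $H\subset H'\subset H\cup B(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By polygonal approximation, Lemma \ref{comp} and \eqref{add}, it suffices to bound the release rate while one segment grows. By Irwin's formula and \eqref{QG}, this rate is at most the value of $Q$ at the current tip, for the current transfer. In (a) this value is at most $CR^{-1}\|\phi\|_B^2$, by monotonicity and \eqref{crude}. In (b), estimate \eqref{crude} shows that all these transfers tend to $\phi$ near $x$ as $r\to0$, and we conclude by Lemma \ref{basic}(b).
\end{proof}

The next estimate says that a crack through $x$ can be replaced by any other one at a cost controlled by the \emph{variation} of $Q$.

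\begin{lemma}[Lower bound]\label{lower}
If $x\in K\cap K'$ and $K'=K$ outside $\overline B(x,r)$, with $B(x,2r)\subset B$, then
\[
\RR(\phi,K')\ge-C\int_0^{2r}\rho\,\partial_\rho Q(x,\rho)\,d\rho .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a competitor, with profile $z$, and let $\xi_0=\log r$. By \eqref{ident},
\[
\|\zeta\|_B^2+2(\phi,\chi\zeta)=\int e^\xi\big(\tilde D(z)+2\tilde D(w,\chi z)\big)d\xi .
\]
For $\xi<\xi_0$ the bracket is $\tilde D(w+z)-\tilde D(w)\ge-\tilde D(w)$, because $\phi+\zeta$ vanishes on $K'$. For $\xi>\xi_0$, both $w$ and $z$ vanish on $K$, and we can use the Cauchy--Schwarz inequality for $\tilde D$. We have $\tilde D(\chi z)\le C(\tilde D(z)+|z|_\circ^2)$. Since $z=0$ for large $\xi$, an integration by parts gives
\[
\int_{\xi_0}^\infty e^\xi|z|_\circ^2\le4\int_{\xi_0}^\infty e^\xi|z_\xi|_\circ^2\le C\int_{\xi_0}^\infty e^\xi\tilde D(z).
\]
The cross term can thus be absorbed, at the cost of $C\int_{\xi_0}^{\xi_0+\log2}e^\xi\tilde D(w)$. We conclude with $\tilde D(w)\le3D(w)=\rho\,\partial_\rho Q$.
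\end{proof}

\subsection{Rotation of the modes}
The following is an adiabatic theorem: across scales, $w$ is transported in a parallel way in the bundle of rotated kernels. For infinitesimal angles it agrees with the formula of Cotterell and Rice \cite{cr}; see also \cite[Section 4]{lln} for small perturbations of a tip. Here the total rotation is not assumed to be small. Put $\mathbf n:=n_1+in_2$, and extend $\langle\cdot,\cdot\rangle$ bilinearly.

\begin{lemma}\label{adia}
Let $\gamma:[0,l]\to\R^2$ be parametrized by arclength, with $\gamma(0)=0$ and $|\gamma(a)-\gamma(b)|\ge|a-b|/2$. Let $(K,\phi)$ be a solution in $B(0,l/2)$, where $K$ is the trace of this arc. Assume that, for some $\e\le1$,
\[
\sum_{j\ge0}\Big(1-\frac{|\gamma(2^{-j}l)|}{2^{-j}l}\Big)\le\e,\qquad1\le Q(0,\cdot)\le1+\e .
\]
Then there is a continuous function $\vartheta$ on $(-\infty,\log l-3]$ with two properties. First, $\vartheta(\xi)+\pi$ is within $C\sqrt\e$ of the continuous argument of every point of $K$ of modulus $e^\xi$. Second, the function
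\[
\xi\mapsto e^{i\sqrt3\,\vartheta(\xi)/2}\,\big\langle w(\xi,\cdot+\vartheta(\xi)),\mathbf n\big\rangle
\]
has oscillation at most $C\sqrt\e$.
\end{lemma}

\begin{proof}
\emph{Step 1: geometry.} Let $\Gamma$ be the image of the arc in the cylinder of the variables $(\xi,\theta)$. Let $\alpha$ be the angle between $\gamma'$ and the radial direction. Since $a-|\gamma(a)|=\int_0^a(1-\cos\alpha)$, the hypothesis gives
\[
\int_\Gamma\sin^2\alpha\,d\Hh\le2\int_\Gamma(1-\cos\alpha)\,d\Hh\le C\e .
\]
By the coarea formula, the set $Z$ of levels $\xi$ which $\Gamma$ meets more than once has measure at most $C\e$.

Let $f_0$ be the continuous determination of $\theta-\pi$ along $\Gamma$. Let $f$ be its Whitney extension to the cylinder, and $d:=\dist(\cdot,\Gamma)$. Consider a Whitney square $P$, of side $\delta\le C$. By the chord-arc condition, the points of $\Gamma$ used to define $f$ on $P$ lie in a subarc $\Gamma_P$ of length at most $C\delta$. Thus, on $P$,
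\[
|\nabla f|+d|\nabla^2f|\le\frac C\delta\int_{\Gamma_P}|\sin\alpha|\le C .
\]
The integral over $P$ of the square of the left side is at most $C\delta\int_{\Gamma_P}\sin^2\alpha$. For each dyadic $\delta$ the arcs $\Gamma_P$ have bounded overlap. Hence the function $m\ge0$ defined for $\xi\le\log l-2$ by
\[
m(\xi)^2:=\int\big(|\nabla f|^2+d^2|\nabla^2f|^2\big)d\theta+\Big(\operatorname*{osc}_{\Gamma\cap\{|\xi'-\xi|\le1\}}f_0\Big)^2+\mathbf 1_Z(\xi)
\]
is bounded and satisfies $\int m^2\le C\e$. Write $f_0(\xi)$ for the value of $f_0$ at the first point of level $\xi$, and let $\vartheta$ be its mollification at unit scale. Then $|\vartheta-f_0|+|\vartheta'|+|\vartheta''|\le Cm$. The oscillation in the definition of $m$ is at most $C\sqrt\e$, which gives the first property.

\emph{Step 2: a test function.} Extend $n_1,n_2$ periodically from $[-\pi,\pi]$; they are then $C^{1,1}$. Let $N_\vartheta$ be the rotation of $N$ by $\vartheta$, and put
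\[
p(\xi):=e^{i\sqrt3\,\vartheta/2}\,\mathbf n(\cdot-\vartheta).
\]
Since $n_1'=-\frac{\sqrt3}2n_2$ and differentiation is antisymmetric, $p_\xi$ is orthogonal to $N_\vartheta$. Also $|p_\xi|_\circ\le Cm$.

The function $p$ does not vanish on $\Gamma$, so we modify it. On the cylinder cut along $\Gamma$, choose the branch of $\theta$ for which $\Theta:=\theta-f$ equals $\pm\pi$ on the two sides of $\Gamma$. Put
\[
z:=e^{i\sqrt3\,\vartheta/2}\,\mathbf n(\Theta),
\]
where $\mathbf n$ now stands for the smooth trigonometric expression on $\R$. It has double zeros at $\pm\pi$, so $|\mathbf n(\Theta)|\le Cd^2$ and $|\mathbf n'(\Theta)|\le Cd$. Thus $z$ is $C^{1,1}$ and vanishes on $\Gamma$.

By the chain rule, $z_\xi$, $z_{\xi\xi}$ and $z_{\xi\theta}$ have norms at most $Cm$ in $L^2(d\theta)$. For $\xi\notin Z$, it also shows that $z(\xi,\cdot)$ is within $Cm$ in $H^2$ of $e^{i\sqrt3\vartheta/2}\mathbf n(\cdot-f_0(\xi))$, which lies in the kernel of $q$. For $\xi\in Z$ we have $m\ge1$. Therefore, for the real and imaginary parts,
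\begin{equation}\label{test}
D(z)+|z-p|_\circ^2\le Cm^2 .
\end{equation}

\emph{Step 3: the equation.} Let $y$ be a profile vanishing on $\Gamma$, with compact support in $\xi$. Apply \eqref{ident} to the profile $e^{-\xi}y$; the left side is zero. After one integration by parts we find
\[
\frac23\int\langle w_\xi,y\rangle\,d\xi=\int D(w,y)\,d\xi-2\iint w_{\xi\xi}\,y_\xi\,d\theta\,d\xi .
\]
The right side is at most $C(\int D(w))^{1/2}(\int D(y))^{1/2}$ in absolute value, and $\int D(w)\le\e$. Take $y=\eta z$, where $\eta(\xi)=1$ on an interval $[\xi_1,\xi_2]$ and decreases to $0$ on the two adjacent unit intervals. Then $\int D(y)\le C$ by \eqref{test}, so $|\int\eta\langle w_\xi,z\rangle|\le C\sqrt\e$. Now
\[
\frac d{d\xi}\langle w,p\rangle=\langle w_\xi,z\rangle+\langle w_\xi,p-z\rangle+\langle w,p_\xi\rangle .
\]
By \eqref{gap} and Lemma \ref{basic}(a), the distance from $w$ to $N_\vartheta$ in the norm $|\cdot|_\circ$ is at most $C(\sqrt{D(w)}+m)$. Since $p_\xi\perp N_\vartheta$, the last two terms are bounded by $C(D(w)+m^2)$, whose integral is at most $C\e$. Finally $\langle w,p\rangle$ varies by at most $C\sqrt\e$ on any unit interval. Multiplying by $\eta$ and integrating, we see that its values at $\xi_1$ and $\xi_2$ differ by at most $C\sqrt\e$.
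\end{proof}

\section{Blow up}\label{blow}

From now on $K(t)$ is a progressive evolution. We write $\Pi_t:=\Pi_{K(t)}$ and $\phi(t)=\Pi_th(t)$. The crack is continuous for the Hausdorff distance. Hence the active pairs $(x,t)$ form a closed set and satisfy $x\in K(t)$. Every new point of $\Omega$ is active at the first time it belongs to the crack.

\subsection{Localization}

\begin{lemma}\label{incr}
Let $s<t$ with $\Delta:=\Hh(K(t)\setminus K(s))\le\ell_0$. For every crack $K'$ between $K(s)$ and $K(t)$, we have $\|\Pi_{K'}h(s)-\phi(s)\|_*^2\le\Delta$ and
\begin{equation}\label{delta}
E(g(s),K')-E(g(s),K(t))\ge\Hh(K(t)\setminus K')-\delta(s,t),
\end{equation}
where $\delta(s,t):=2\sqrt\Delta\int_s^t\|\dot h\|_*$. Moreover $\phi$ is continuous in $H^2(\Omega)$ and has bounded variation in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
The first estimate, and with it the continuity, follows from \eqref{stab} and \eqref{proj}. By \eqref{bal} and this estimate,
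\[
\E(g(s),K(t))-\E(g(s),K(s))=2\int_s^t\big((\Pi_\tau-\Pi_t)h(\tau),\dot h(\tau)\big)_*d\tau\le\delta(s,t).
\]
Since $\E(g(s),K(s))\le\E(g(s),K')$, we obtain \eqref{delta}.

Evaluation at $y\in\Omega$ is represented by some $v_y\in X_{K(0)}$, with $\|v_y\|_*\le C$. The function $M(t):=\int_\Omega\|\Pi_tv_y\|_*^2\,dy$ is bounded and nonincreasing. As $\Pi_s-\Pi_t$ is an orthogonal projection,
\[
\|(\Pi_s-\Pi_t)h(s)\|_{L^2(\Omega)}\le\sqrt\Delta\,\sqrt{M(s)-M(t)}\le\Delta+M(s)-M(t).
\]
Together with the absolute continuity of $h$, this bounds the variation.
\end{proof}

Note that the sum of the $\delta(t_i,t_{i+1})$ over a partition tends to zero with the mesh.

\begin{proposition}\label{active}
If $x$ is active at time $t_0$, then $Q(\phi(t_0);x)\ge1$.
\end{proposition}

\begin{proof}
Assume that $Q<1$, and take $\kappa$ and a small $r$ from Lemma \ref{upper}(b), in a disc around $x$. Let $s<t$ be close to $t_0$. Remove from $K(t)$ the components of $K(t)\setminus K(s)$ which meet $B(x,r/2)$, and call the result $K'$. These components lie in $B(x,r)$, and $\Pi_{K'}h(s)$ is close to $\phi(t_0)$. By \eqref{delta} and Lemma \ref{locglob},
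\[
(1-\kappa)\,\Hh\big((K(t)\setminus K(s))\cap B(x,r/2)\big)\le\delta(s,t).
\]
Summing over finer and finer partitions, we see that the crack is constant in $B(x,r/2)$ for times near $t_0$.
\end{proof}

We now fix an active pair $(x_0,t_0)$. By Lemma \ref{basic}(d), there is a small disc $B$ centered at $x_0$ such that no other point of $\overline{2B}\subset\Omega$ is active at $t_0$. By compactness, during a short interval $I$ around $t_0$ the crack changes in $2B$ only within a small neighborhood of $x_0$. This neighborhood shrinks to $x_0$ as $I$ shrinks to $t_0$.

Releases are now computed in $B$, and constants may depend on $B$ and on the evolution. Put $\ell(t):=\Hh(K(t)\cap B)$. For $s,t\in I$, let $\phi_{s,t}$ be the transfer of $\phi(s)$ to $K(t)$.

\begin{lemma}[Local balance and stability]\label{local}
There is a continuous nondecreasing function $\omega$ such that, for times in $I$,
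\begin{gather}
\|\phi_{s,t}-\phi_{s',t}\|_B\le|\omega(s)-\omega(s')|,\label{L0}\\
\RR(\phi(s),K(t))\ge\ell(t)-\ell(s)-C\int_s^t(\ell(t)-\ell(\tau))\,d\omega(\tau)\qquad(s<t).\label{L1}
\end{gather}
If a crack $K'\supset K(s)$ adds a length at most $\ell_0$, within a small disc of radius $r$ contained in $\frac14B$, then
\begin{equation}\label{L2}
\RR(\phi(s),K')\le(1+Cr^\beta)\,\Hh(K'\setminus K(s)).
\end{equation}
\end{lemma}

\begin{proof}
In $2B\setminus\frac14B$, the function $\phi(s)-\phi(s')$ vanishes on a fixed crack and is biharmonic outside it. By Caccioppoli's inequality, its $H^2$ norm on $B\setminus\frac12B$ is at most $C\|\phi(s)-\phi(s')\|_{L^2(\Omega)}$. A cutoff of this function has the same boundary data as the solution $\phi_{s,t}-\phi_{s',t}$. This gives \eqref{L0}, with $\omega$ a multiple of the variation of $\phi$ in $L^2$.

Take a partition $(\tau_i)$ of $[s,t]$, with increments $\ell_i$ of $\ell$. For a solution $\psi$ associated with $K(\tau_i)$, put $\RR_i(\psi):=\RR(\psi,K(\tau_{i+1}))$. By Lemma \ref{upper}(a), this quadratic form is at most $C\ell_i\|\psi\|_B^2$. Let $\psi_i$ be the Airy function for the load $g(\tau_i)$ and for the crack equal to $K(\tau_i)$ in $B$ and to $K(\tau_{i+1})$ outside. By Lemmas \ref{incr} and \ref{locglob}, and by \eqref{L0},
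\[
\RR_i(\psi_i)\ge\ell_i-\delta(\tau_i,\tau_{i+1}),\qquad\|\psi_i-\phi_{s,\tau_i}\|_B\le\omega(\tau_i)-\omega(s)+o(1)
\]
as the mesh tends to zero. By \eqref{add},
\[
\RR(\phi(s),K(t))=\sum_i\RR_i(\phi_{s,\tau_i})\ge\sum_i\ell_i\big(1-C(\omega(\tau_i)-\omega(s))\big)-o(1).
\]
Passing to the limit and integrating by parts gives \eqref{L1}. Finally, \eqref{L2} follows from \eqref{stab} and Lemma \ref{locglob}.
\end{proof}

Let $(L,\Phi_k)$ be any blow-up limit of $(K(t_0),\phi(t_0))$ at $x_0$, after a rotation. Then
\begin{equation}\label{limstab}
\RR(\Phi_k,K')\le\Hh(K'\setminus L)\quad\text{for all admissible }K'\supset L\text{ with }K'\setminus L\text{ bounded}.
\end{equation}
Indeed, if $K'\setminus L$ is polygonal, we attach it to the rescaled cracks by segments of vanishing length, and pass to the limit in \eqref{L2} by Lemma \ref{comp}. The general case follows by approximation.

Since $x_0$ is active, at least one of two cases occurs. There is an \emph{arrival} if $t_0>0$ and $\ell(s)<\ell(t_0)$ for all $s<t_0$. There is a \emph{departure} if $t_0<T$ and $\ell(t)>\ell(t_0)$ for all $t>t_0$.

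\subsection{Arrival}

\begin{proposition}\label{arr}
In the case of an arrival, $Q(\phi(t_0);x_0)=1$.
\end{proposition}

\begin{proof}
Let $s_n\uparrow t_0$, and let $r_n\to0$ be the supremum of $|y-x_0|$ over $(K(t_0)\setminus K(s_n))\cap B$. Rescale at $x_0$ with scale $r_n$. Along a subsequence, $(K(t_0),\phi(t_0))$ converges to a cracktip $(L,\Phi_k)$. By \eqref{L0}, monotonicity and Lemma \ref{basic}(a), the functions $\phi_{s_n,t_0}$ have the same limit. The sets $K(s_n)$ converge to an admissible subset of $L$, which must be $L-ae_1$ for some $a\in[0,1]$.

We claim that $a\ge\frac12$. There are points $y_n$ with $r_n/2\le|y_n-x_0|\le r_n$ which are active at times $\tau_n\in(s_n,t_0]$. The rescalings of $(K(\tau_n),\phi(\tau_n))$ subconverge to a solution whose crack is $L-a'e_1$, with $a'\le a$. By Lemma \ref{basic}(b), it has $Q\ge1$ at the limit of the points $y_n$. This limit is therefore the tip, so $a'\ge\frac12$.

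By \eqref{add}, Lemma \ref{comp} and \eqref{irwin},
\begin{equation}\label{limrel}
r_n^{-1}\RR(\phi(s_n),K(t_0))=-r_n^{-1}\RR(\phi_{s_n,t_0},K(s_n))\longrightarrow G(k)\,a .
\end{equation}
On the other hand $\ell(t_0)-\ell(s_n)\ge\dist(x_0,K(s_n))=(a+o(1))r_n$. Thus \eqref{L1} gives $G(k)\ge1$. We conclude by \eqref{limstab} and Lemma \ref{kink}.
\end{proof}

\subsection{Departure}
We need a property of corners. It takes the place of any computation of kinking angles.

\begin{lemma}\label{corner}
Let $S,S'$ be disjoint open sectors with vertex $0$ and a common side. Assume that their openings satisfy $\alpha\ne\alpha'$ and $\alpha\ne\pi$. Let $\phi$ be biharmonic in $S\cup S'$ and $H^2$ near $0$, and assume that it vanishes on the sides near $0$. If the two traces of $\Delta\phi$ on the common side agree near $0$ up to a fixed sign, then $\phi|_S$ extends smoothly to $\overline S\setminus\{0\}$.
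\end{lemma}

\begin{proof}
By Kondrat'ev's theorem \cite{ko,gr}, $\phi|_S$ has a differentiable asymptotic expansion at $0$. Its terms are solutions in the infinite sector of the form $r^{\nu+1}P_\nu(\log r,\theta)$, where $P_\nu$ is polynomial in $\log r$ and
\begin{equation}\label{char}
\sin^2(\nu\alpha)=\nu^2\sin^2\alpha,\qquad\operatorname{Re}\nu>0 .
\end{equation}
The same holds in $S'$, with $\alpha'$ in place of $\alpha$.

Every nonzero term in $S$ contributes to the trace of $\Delta\phi$ on the common side $\theta=0$. Indeed, the leading coefficient $f$ of $P_\nu$ solves
\[
(\partial_\theta^2+(\nu+1)^2)(\partial_\theta^2+(\nu-1)^2)f=0,\qquad f=f'=0\ \text{ at }0\text{ and }\alpha .
\]
If also $f''(0)=0$, then $f'$ is a nonzero multiple of $\sin(\nu\theta)\sin\theta$. Hence $\sin(\nu\alpha)=0$, which contradicts \eqref{char}.

So each exponent present in $S$ solves \eqref{char} for both $\alpha$ and $\alpha'$. The large roots for $\alpha$ satisfy $\alpha|\operatorname{Im}\nu|=\log|\nu|+O(1)$. The same holds for $\alpha'$, unless $\alpha'=\pi$, in which case the roots are real. There are therefore finitely many common roots, and the expansion in $S$ is a finite sum.

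Let $\psi$ be the difference between $\phi|_S$ and this sum. It vanishes to infinite order at $0$. For a radial cutoff $\chi$ near $0$, the Mellin transform of $\chi\psi$ is thus entire. It solves the boundary value problem above with a right side of exponential type in $\nu$, because $\Delta^2(\chi\psi)$ is supported in an annulus. By variation of constants it is, for each $\theta$, a quotient of entire functions of exponential type. Being entire, it is itself of exponential type, with a bound independent of $\theta$. By the Paley--Wiener theorem $\psi=0$ near $0$, and by analyticity $\psi=0$ in $S$.
\end{proof}

\begin{proposition}\label{dep}
In the case of a departure, every blow-up limit of $(K(t_0),\phi(t_0))$ at $x_0$ has $k=(\pm1,0)$. In particular $Q(\phi(t_0);x_0)=1$.
\end{proposition}

\begin{proof}
Let the rescalings at scales $r_n\to0$ converge to $(L,\Phi_k)$. By \eqref{limstab} and Lemma \ref{kink}, it suffices to prove that $G(k)=1$.

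\emph{Step 1: a continuous family of minimizers.} For $a\in[0,1]$, choose $t_n(a)\ge t_0$ with $\ell(t_n(a))=\ell(t_0)+ar_n$. Then $t_n(1)\to t_0$.

The points added in $B$ up to time $t_n(1)$ lie within $Cr_n$ of $x_0$. Otherwise there would be active points at distances $\rho_n$ with $r_n/\rho_n\to0$ and $\rho_n\to0$. At scale $\rho_n$, the corresponding cracks have the same limit as $K(t_0)$, namely a half-line with tip $0$. But the limit solution has $Q\ge1$ at a point of modulus $1$, which contradicts Lemma \ref{basic}(c).

The rescalings of $K(t_n(a))\cap B$ are $1$-Lipschitz in $a$ for the Hausdorff distance. Along a subsequence they converge to a continuous nondecreasing family of connected sets $K_a\supset L$. By \eqref{L1}, Lemma \ref{comp} and Go\l\k{a}b's semicontinuity theorem (see \cite{dt}),
\[
\RR(\Phi_k,K_a)\ge a\ge\Hh(K_a\setminus L).
\]
By \eqref{limstab}, both inequalities are equalities. Let $\phi_a$ be the transfer of $\Phi_k$ to $K_a$. From \eqref{add} we obtain, for all $K'$ as in \eqref{limstab},
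\begin{equation}\label{min}
\RR(\phi_a,K')\le\Hh(K'\setminus L)-\Hh(K_a\setminus L).
\end{equation}

\emph{Step 2: $K_1$ is a finite tree.} Let $y\in K_1\setminus L$ be a point which does not disconnect $K_1$. By local connectedness, for small $r$ there is a closed connected set $K'\subset K_1\setminus\{y\}$ which contains $K_1\setminus B(y,r)$. The transfer of $\phi_1$ to $K'$ tends to $\phi_1$ as $r\to0$, by \eqref{crude}. If $Q(y)<1$, Lemma \ref{upper}(b) and \eqref{add} give $\RR(\phi_1,K')\ge-\kappa\Hh(K_1\setminus K')$. This contradicts \eqref{min}.

By Lemma \ref{basic}(d), there are thus finitely many such points $y$. Join them successively to $L$ by arcs in $K_1$, stopping each arc when it meets the set already constructed. No proper subcontinuum of a continuum contains all its non-cut points \cite[Chapter VI]{na}. Applying this in a large disc, we see that the resulting tree is all of $K_1$. Its edges outside $L$ will be called \emph{new}.

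\emph{Step 3: the open new edges are smooth.} Fix a compact part of an open new edge. We claim that, for some $\kappa\in(0,1)$, we have $Q(y,\kappa\rho)\le(1-\kappa)Q(y,\rho)$ for all $y$ in it and all $\rho\le1$.

Otherwise take counterexamples with $\kappa\to0$, and put $r=\sqrt\kappa\,\rho$. Normalize $\phi_1$ by $Q(y,\rho)^{1/2}$. By Lemma \ref{basic}, the rescalings of $K_1$ at $y$ and scale $r$ subconverge to a half-line. So the points $p,p'$ where the edge first leaves $B(y,r)$, in its two directions, satisfy $|p-p'|=o(r)$. Remove the open subarc from $y$ to $p'$ and add $[p,p']$. This saves a length $r-o(r)$, while Lemma \ref{lower} gives $\RR\ge-o(r)$. This contradicts \eqref{min} and proves the claim.

Hence $Q(y,\rho)\le C\rho^{2\sigma}$ for some $\sigma\in(0,1)$. Now replace a subarc $\gamma$ of small length $l$ by its chord. By \eqref{min} and Lemma \ref{lower}, the chord has length at least $l-Cl^{1+2\sigma}$. Equivalently, the mean square oscillation of $\gamma'$ on the subarc is at most $Cl^{2\sigma}$. By Campanato's criterion the edge is $C^{1,\sigma}$.

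Let $u_a$ be a displacement with Airy function $\phi_a$ in the simply connected set $\R^2\setminus K_a$. Let $u'$ be a displacement outside $K'$ which equals $u_a$ off a compact set. By weak duality, its elastic energy exceeds that of $u_a$ by at least $-\RR(\phi_a,K')$. So \eqref{min} says that $(u_a,K_a)$ minimizes elastic energy plus length under compactly supported deformations of the new edges.

By Schauder theory for the traction problem, $u_a$ is $C^{1,\sigma}$ up to both sides of an open edge. On a traction-free side the stress has rank at most one, so the energy density is $(\Delta\phi_a)^2$. The first variation therefore shows that the suitably oriented curvature $\varkappa$ satisfies
\begin{equation}\label{EL}
\varkappa=(\Delta\phi_a^+)^2-(\Delta\phi_a^-)^2 .
\end{equation}
Taking $a=1$ and iterating the Schauder estimates, we find that the edges are $C^\infty$. Equation \eqref{EL} holds for every $a$, on the part of the edges interior to $K_a$.

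\emph{Step 4: the new edges are straight.} The set $K_a$ meets each edge in an initial subarc, whose length is continuous in $a$. So each interior point $y$ of a new edge is a smooth tip of some $K_a$. Let $k'$ be its stress intensity factors. Apply \eqref{min} to short retractions and short extensions of this tip, and blow up. We obtain the hypotheses of Lemma \ref{kink}, so $k'=(\pm1,0)$.

Use smooth coordinates which straighten the edge and are isometric to first order at $y$. The expansion at a smooth tip \cite{ko,gr} reads
\[
\phi_a=\Phi_{k'}+c\,x_2^2+O(r^{9/4}),
\]
and can be differentiated twice. The Hessian of $\Phi_{(1,0)}$ vanishes on both sides of $L$. So both traces of $\Delta\phi_a$ tend to $2c$ at $y$, and \eqref{EL} gives $\varkappa(y)=0$. As $y$ was arbitrary, the edges are segments.

\emph{Step 5: the corner.} For small $a>0$, the set $K_a$ consists of $L$ and of $J\ge1$ segments attached to it, whose tips have $Q=1$. They all start from $0$: this follows from Lemma \ref{basic}(b),(c) by letting $a\to0$. Their directions $\tau_1,\dots,\tau_J$, together with $-e_1$, divide the plane into $J+1$ sectors.

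On each segment the traces of $\Delta\phi_a$ are analytic, so by \eqref{EL} they agree up to a fixed sign. But $\nabla^2\phi_a$ is unbounded near the tip of the segment, in both adjacent sectors. By Lemma \ref{corner}, these two sectors have the same opening. Hence all the sectors do, and $\sum_j\tau_j=e_1$.

Finally we use Rice's $J$-integral in the direction $e_1$, that is, the flux of the first row of the divergence-free energy-momentum tensor. The sides of $L$ do not contribute, since their normal is orthogonal to $e_1$. The two sides of each new segment cancel, by \eqref{EL}. The origin does not contribute, since $Q(\phi_a;0)=0$ by Lemma \ref{basic}(c). Each tip is in pure opening mode with $G=1$, and contributes $\tau_j\cdot e_1$. The flux through large circles tends on average to $G(k)$, because $\nabla^2(\phi_a-\Phi_k)\in L^2(\R^2)$. Hence
\[
G(k)=\sum_j\tau_j\cdot e_1=1.\qedhere
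\]
\end{proof}

\section{Regularity of the path}\label{reg}

We keep the notation of Section \ref{blow}, with $I=[t_1,t_2]$. By Propositions \ref{arr} and \ref{dep}, $Q(\phi(t_0);x_0)=1$. In the next proposition and its proof, $o(1)$ denotes a quantity which tends to zero, uniformly, as $I$ shrinks to $t_0$.

\begin{proposition}\label{path}
For $I$ small enough there is a simple arc $\gamma:\ell(I)\to B$, parametrized by arclength, such that $\gamma(\ell(t_0))=x_0$ and
\begin{equation}\label{graph}
K(t)\cap B=\big(K(t_1)\cap B\big)\cup\gamma([\ell(t_1),\ell(t)])\qquad(t\in I).
\end{equation}
Moreover, for $s\in I$ and $b\in\ell(I)$ with $a:=\ell(s)<b$,
\begin{gather}
\dist(\gamma(b),K(s))\ge(1-o(1))(b-a),\label{chord}\\
\gamma'(b)=\frac{\gamma(b)-\gamma(a)}{b-a}+o(1)\quad\text{whenever }\gamma'(b)\text{ exists}.\label{tang}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: there is only one tip.} Let $y_n\in B$ be active at times $t_n\to t_0$, and let $r_n\to0$. Then $y_n\to x_0$. Proposition \ref{active}, monotonicity and Lemma \ref{basic}(b) give
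\begin{equation}\label{pinch}
1\le Q(\phi(t_n);y_n,r_n)\longrightarrow1 .
\end{equation}
So the rescalings of $(K(t_n),\phi(t_n))$ at $y_n$ and scale $r_n$ subconverge to a cracktip with $k_1^2+3k_2^2=1$.

It follows that, for $I$ small, any points $y,y'\in B$ active at times $t,t'\in I$ satisfy
\[
|y-y'|\le2|\ell(t)-\ell(t')|.
\]
Otherwise we rescale a sequence of counterexamples at scale $|y-y'|$. We obtain two nested half-lines, with tips at distance $1$ and Hausdorff distance at most $\frac12$, which is absurd.

Each $b\in\ell(I)$ is the value of $\ell$ at a time of $I$ when some point of $B$ is active. We call this point $\gamma(b)$. Then $\gamma$ is well defined and $2$-Lipschitz. Since each new point is active when it appears, \eqref{graph} holds.

\emph{Step 2: comparison with a chord.} Let $t$ be the first time at which $\ell(t)=b$. Then $y:=\gamma(b)$ is active at $t$. Put $l:=b-\ell(s)$, and let $K'$ be the union of $K(s)$ and a shortest segment from $K(s)$ to $y$. In $B$, the sets $K'$ and $K(t)$ agree outside $\overline B(y,2l)$. By \eqref{add},
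\[
\RR(\phi(s),K(t))=\RR(\phi(s),K')-\RR(\phi_{s,t},K').
\]
We estimate these three terms by \eqref{L1}, \eqref{L2} and Lemma \ref{lower} respectively, and get
\begin{equation}\label{star}
1-\frac{\dist(y,K(s))}l\le\frac Cl\int_s^t(b-\ell(\tau))\,d\omega(\tau)+Cl^\beta+CV_l(\phi_{s,t}).
\end{equation}
Here
\[
V_l(\psi):=\frac1l\int_0^{4l}\rho\,\partial_\rho Q(\psi;y,\rho)\,d\rho
\]
is a nonnegative quadratic form on the solutions associated with $K(t)$.

Let $l_j:=2^{-j}l$, and choose $s_j$ with $\ell(s_j)=b-l_j$ and $s_0=s$. Then $s_j\uparrow t$. We sum \eqref{star} over $j$. The first terms contribute at most $C(\omega(t)-\omega(s))$, and the second at most $Cl^\beta$. For a fixed $\psi$,
\[
\sum_jV_{l_j}(\psi)\le8\big(Q(\psi;y,4l)-Q(\psi;y)\big)\le C\|\psi\|_B^2 .
\]
For $\psi=\phi(t)$ this is $o(1)$, by \eqref{pinch}. Now write $\phi_{s_j,t}=\phi(t)+\sum_{i\ge j}(\phi_{s_i,t}-\phi_{s_{i+1},t})$. Minkowski's inequality and \eqref{L0} give
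\[
\Big(\sum_jV_{l_j}(\phi_{s_j,t})\Big)^{1/2}\le o(1)+C\sum_i\big(\omega(s_{i+1})-\omega(s_i)\big)=o(1).
\]
We have proved that
\begin{equation}\label{sum}
\sum_{j\ge0}\Big(1-\frac{\dist(y,K(s_j))}{l_j}\Big)=o(1).
\end{equation}
All the terms are nonnegative, and the first one gives \eqref{chord}. In particular $\gamma$ is injective, and meets $K(t_1)$ only at its initial point. By the definition of $\ell$, it is parametrized by arclength.

\emph{Step 3: the opening mode at all scales.} Take a sequence of intervals $I$ shrinking to $t_0$, and any $s,t,y,l$ as in Step 2. Rescale at $y$ with scale $l$. By Step 1, the limits of $(K(t),\phi(t))$ are cracktips $(L,\Phi_k)$ with $k_1^2+3k_2^2=1$. By \eqref{chord}, the sets $K(s)$ converge to $L-e_1$. As in \eqref{limrel}, inequality \eqref{L1} gives $k_1^2+k_2^2\ge1$. Therefore $k=(\pm1,0)$.

\emph{Step 4: the arc does not turn.} By \eqref{chord}, the crack $K(t)$ in $B(y,l/2)$ is the trace of the arc $a'\mapsto\gamma(b-a')$, $0\le a'\le l$. By \eqref{chord}, \eqref{pinch} and \eqref{sum}, Lemma \ref{adia} applies at $y$ with $\e=o(1)$. Step 3 applies at every scale smaller than $l$, and shows that
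\[
\langle w(\xi,\cdot+\vartheta(\xi)),\mathbf n\rangle=\pm1+o(1)
\]
uniformly in $\xi$. By continuity the sign is constant. So $e^{i\sqrt3\vartheta/2}$ has oscillation $o(1)$, and so has the continuous function $\vartheta$.

Thus the chords $\gamma(b)-\gamma(b-a')$, for $0<a'\le e^{-3}l$, all have the same direction up to $o(1)$. This extends to $a'\le l$, because by \eqref{chord} the arc stays within $o(l)$ of its chord. Letting $a'\to0$, we obtain \eqref{tang}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
At each time, a compact subset of $\Omega$ contains finitely many active points. So the second sentence of (i) follows from \eqref{graph} and the compactness of $[0,T]$.

Let $(x_0,t_0)$ be active, and put $a_0:=\ell(t_0)$. Suppose first that there is an arrival. By \eqref{chord}, $t_0$ is the first time at which $x_0$ belongs to the crack, and near $x_0$ the crack $K(t_0)$ is the incoming arc. In \eqref{tang}, take $a=\ell(t_1)$, let $b\uparrow a_0$, and then shrink $I$. This shows that $\gamma'$ has an essential left limit at $a_0$.

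Suppose next that there is a departure, and put $l=b-a_0$. By \eqref{tang},
\begin{equation}\label{right}
\gamma'(b)-\frac{\gamma(b)-x_0}l\longrightarrow0\quad\text{as }b\downarrow a_0 .
\end{equation}
By Step 1 above, the crack with tip $\gamma(b)$ is close, at scale $l$, to the half-line from $\gamma(b)$ through $x_0$. A point $z\in K(t_0)$ with $|z-x_0|=l$ is therefore within $o(l)$ of $\gamma(b)$ or of $2x_0-\gamma(b)$. The first possibility is excluded by \eqref{chord}. Hence, uniformly in such $z$,
\begin{equation}\label{nokink}
\gamma(b)+z-2x_0=o(l).
\end{equation}
At all later times the crack leaves $x_0$ in two asymptotically opposite directions. So $Q(x_0)=0$ by Lemma \ref{basic}(c), and $x_0$ is never active again.

A point $x\in(K(T)\setminus K(0))\cap\Omega$ thus has exactly one arrival and at most one departure. By compactness in time, $K(T)$ consists near $x$ of the incoming arc and possibly an outgoing arc. By \eqref{right} and \eqref{nokink}, the essential right limit of the tangent at $x$ equals its essential left limit. Since this holds at every new point, the arcs are $C^1$, and (i) is proved. For $x\in K(0)$, the same two formulas give (iii).

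The first assertion of (ii) is Proposition \ref{dep} for a departure, and Step 3 above for an arrival. If $x\notin K(0)$, the crack $K(t)$ has a tangent at $x$ by (i). There are then at most two possible limits, which differ by a sign. The set of limits is connected, so the limit is unique.
\end{proof}

\end{document}
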